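\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts}

\def\const{\mathrm{const}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}

\newenvironment{proof}[1][Proof]{\noindent\textit{#1.} }{\hfill$\Box$\medskip}

\title{Analytically Integrable Billiards and Confocal Conics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine all bounded planar billiards with piecewise $C^2$ boundary which have a non-constant real-analytic first integral. They are the rational polygons and the domains bounded by confocal conics and by lines of symmetry of the confocal family. The table may be non-convex, and may have holes and arbitrary corners. In particular, for these billiards analytic integrability is equivalent to polynomial integrability. The main new result is local: two curved mirrors which cross, and which preserve the same analytic function on the nearby lines, are confocal conics. The remaining case is reduced to the recent solution of the Birkhoff conjecture for smooth ovals.
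\end{abstract}

\tableofcontents

\section{Introduction}

The closure theorem of Poncelet reflects a conservation law. All segments of a billiard trajectory in an ellipse touch one confocal conic, and the parameter of that conic is a first integral. The same function is preserved by reflection in every other member of the confocal family. Hence the billiard is integrable in any domain cut out by confocal conics. These domains form a large class: most of them have corners, and many are non-convex or have a hole. Their periodic trajectories, in all dimensions, were described by Dragovi\'c and Radnovi\'c \cite{DR1}; for reflex corners, see \cite{DR2}.

\smallskip

It is natural to ask whether there are other integrable billiards with curved walls. For smooth convex tables this is the conjecture of Birkhoff and Poritsky \cite{Por}. Bialy proved that a table whose whole phase cylinder is foliated by non-contractible invariant curves is a disc \cite{Bi}. The conjecture was established near ellipses in \cite{ADK,KS}, and for centrally symmetric tables with a sufficiently large foliated region in \cite{BM2}. Recently, two preprints of OpenAI \cite{OA1,OA2} proved it for all smooth ovals of positive curvature which are integrable near the boundary. All these theorems concern a single smooth closed convex curve.

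\smallskip

For general tables, the classification has been known when the integral is a polynomial in the velocity. Bolotin began that study and listed the confocal examples \cite{Bo1,Bo2}. After the work of Bialy and Mironov \cite{BM1}, Glutsyuk proved that the list is complete \cite{Gl2}. These proofs start from the fact that a polynomial integral makes the walls algebraic. An analytic integral gives no such information directly.

\smallskip

In this paper we prove the converse to the integrability of confocal billiards for arbitrary tables and arbitrary analytic integrals (Theorem \ref{th:main}): {\it a bounded planar billiard with piecewise $C^2$ boundary has a non-constant real-analytic first integral if and only if it is a rational polygon, or is bounded by confocal conics and lines of symmetry of their family.} Analyticity is required up to the boundary. Integrals which are only smooth are not treated here.

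\smallskip

Most of the paper is devoted to a local statement, Theorem \ref{th:corner}: {\it one corner between two curved walls already forces these walls to be confocal conics.} Near the corner, the integral produces a two-parameter family of closed billiard $2n$-gons. For $n=2$ these are the virtual quadrilaterals of Darboux studied in \cite[Section 7]{DR1}, and a theorem of Glutsyuk \cite{Gl1} applies. For $n\ge3$, we show first that the walls are algebraic, and then that one of them has an algebraic caustic. This part does not use \cite{OA1,OA2}. Those preprints enter once, in the case when a wall continues to a smooth closed curve.

\smallskip

Several tools come from earlier work. Identity (\ref{eq:hess}) is a local form of the Hessian identity of Tabachnikov \cite{Ta} and of Bialy and Mironov \cite{BM1}. We use Abel's elimination method, familiar from web geometry \cite{PP}, and K\"ahler differentials in the manner of Ax \cite{Ax}. The passage from an algebraic caustic to a rational integral is that of \cite{Gl3}. Finite systems for the jets of a chain of reflections appear in \cite{OA2}. The preprint \cite{Iv} on Ivrii's conjecture also derives a conic from an invariant family of lines, so our Section \ref{sec:caustic} is related to it; we use no result of that preprint.

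\smallskip

Section \ref{sec:mirrors} describes an analytic integral near a tangent line of a wall. In Section \ref{sec:corner} we construct the closed polygons at a corner. Algebraicity of the walls is proved in Section \ref{sec:algebraic}, and the local theorem in Section \ref{sec:caustic}. Section \ref{sec:tables} contains the classification of tables.

\section{First Integrals and Their Mirrors}\label{sec:mirrors}

\subsection{Integrals as Functions of Lines}

Put $e(\varphi)=(\cos\varphi,\sin\varphi)$. The oriented line through a point $X$ with direction $e(\varphi)$ has coordinates $(\varphi,p)$, where $p=X\wedge e(\varphi)$. For an open set $U$ in the plane, $\mathcal L(U)$ denotes the set of oriented lines meeting $U$.

Let $X(s)$ be a curve parametrized by arc length, with $X'(s)=e(\psi(s))$. {\it Reflection} at $X(s)$ interchanges the lines through this point with directions $\psi+\delta$ and $\psi-\delta$. It acts on whole lines, so real and virtual reflections are not distinguished. Since
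\begin{equation}\label{eq:area}
dp\wedge d\varphi=\sin\delta\,ds\wedge d\delta,
\end{equation}
reflection preserves the area form $dp\wedge d\varphi$.

\begin{definition}{\rm
A {\it table} is a bounded connected open set $\Omega\subset\mathbb R^2$ whose boundary consists of finitely many disjoint simple closed curves, each made of finitely many compact regular $C^2$ arcs. These arcs are its {\it sides}. An {\it analytic first integral} is a real-analytic function $F(X,\varphi)$ on a neighbourhood of $\overline\Omega\times S^1$ which is constant along free motion in $\Omega$ and invariant under reflection at the sides.}
\end{definition}

We may take the neighbourhood to be $U\times S^1$ with $U$ connected. Then $e(\varphi)\cdot\nabla_XF=0$ on all of it. Even for a non-convex table, $F$ takes the same value on different segments of one line.

\begin{lemma}\label{lem:lines}
There is an analytic function $I$ on $\mathcal L(U)$ such that $F(X,\varphi)=I(\varphi,X\wedge e(\varphi))$.
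\end{lemma}

\begin{proof}
Consider the open set of triples $(X,\varphi,t)$ with $X\in U$ and $X+te(\varphi)\in U$. Each of its parts $t>0$ and $t<0$ is homeomorphic to $U\times U$ without the diagonal, and is therefore connected. The two parts are joined along $t=0$. The analytic function $F(X+te(\varphi),\varphi)-F(X,\varphi)$ vanishes for small $t$, so it vanishes on the whole set.
\end{proof}

The set $\mathcal L(U)$ does not change when $U$ is replaced by its convex hull. From now on, $U$ is a convex open set and $I$ is a non-constant analytic function on $\mathcal L(U)$.

\begin{definition}{\rm
A {\it mirror} of $I$ is a regular $C^2$ arc in $U$ such that reflection at each of its points preserves $I$.}
\end{definition}

\subsection{The Integral near a Tangent Line}

The envelope of a family of lines $p=h(\varphi)$ is
$$
X(\psi)=h'(\psi)e(\psi)-h(\psi)e(\psi+\pi/2).
$$
Its signed radius of curvature is $R=h+h''$. The lines through $X(\psi)$ are $(\psi+\delta,\ h(\psi)\cos\delta+h'(\psi)\sin\delta)$.

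\begin{lemma}\label{lem:hess}
{\rm(a)} The function $I$ has a constant value $c$ on the tangent lines of an oriented mirror.

{\rm(b)} Suppose that these lines form an analytic graph $p=h(\varphi)$, with $R\ne0$. Let $k$ be the order of $I-c$ along the graph, and let $v(\psi)=\partial_p^kI(\psi,h(\psi))$. Then
\begin{equation}\label{eq:hess}
v^3R^k=\const\ne0.
\end{equation}
\end{lemma}

\begin{proof}
(a) The function $F(X(s),\psi(s)+\delta)$ is even in $\delta$, so $\partial_\varphi F=0$ at $\delta=0$. Together with $e\cdot\nabla_XF=0$, this gives $\frac d{ds}F(X(s),\psi(s))=0$.

(b) On the lines through $X(\psi)$ we have
$$
p-h(\varphi)=-\tfrac12R\delta^2-\tfrac16R'\delta^3+O(\delta^4).
$$
Consequently, on these lines,
$$
k!\,(I-c)=\left(-\tfrac12R\delta^2\right)^k
\left(v+\Bigl(v'+\frac{kvR'}{3R}\Bigr)\delta+O(\delta^2)\right).
$$
This is even in $\delta$, so $3v'R+kvR'=0$.
\end{proof}

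\begin{lemma}\label{lem:tangent}
Let $O$ be a point of a mirror $\gamma$, possibly an endpoint, such that $\gamma$ is not straight in any neighbourhood of $O$. Then, near $O$, $\gamma$ lies in an analytic mirror of non-zero curvature which has $O$ as an interior point. If $p=h(\varphi)$ are the tangents of this mirror, then near the tangent at $O$
\begin{equation}\label{eq:normal}
I=c+E\cdot(p-h(\varphi))^k,
\end{equation}
where $k\ge1$, and $E$ is analytic and does not vanish.
\end{lemma}

\begin{proof}
Take $O$ as the origin, with the tangent line $(0,0)$. Near $(0,0)$, the set $I=c$ consists of finitely many analytic half-branches. There are sub-arcs of $\gamma$ with non-zero curvature which tend to $O$, and we may assume that their tangents all lie on one half-branch. This half-branch is a graph $p=h(\varphi)$, where $h$ is a convergent Puiseux series. Its envelope contains the sub-arcs. Hence $h\not\equiv0$ and $h'\to0$, that is,
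$$
h=a|\varphi|^r+\dots,\qquad a\ne0,\quad r>1.
$$
By analytic continuation, reflection in the envelope preserves $I$ along the whole half-branch near $\varphi=0$. So (\ref{eq:hess}) holds there.

Suppose that $h$ is not analytic at $0$. Its irreducible Weierstrass polynomial $\prod_i(p-h_i(\varphi))$ then has degree at least $2$, and all $h_i$ are $O(|\varphi|^r)$. The $k$-th power of this polynomial divides $I-c$, so $v=O(|\varphi|^{kr})$. As $R=O(|\varphi|^{r-2})$, we obtain $v^3R^k=O(|\varphi|^{k(4r-2)})\to0$. This contradicts (\ref{eq:hess}).

Thus $h$ is analytic. Now (\ref{eq:hess}) gives $v(0)\ne0$ and $R(0)\ne0$, which proves (\ref{eq:normal}). The envelope of the whole graph is a regular analytic arc, and it is a mirror by analytic continuation.

By (\ref{eq:normal}), all tangents of $\gamma$ near $O$ belong to the graph. Wherever the curvature of $\gamma$ is non-zero, $\gamma$ therefore coincides with the envelope, and its curvature $1/R$ is bounded away from zero. Since the curvature is continuous, it has no zeros near $O$.
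\end{proof}

\begin{corollary}\label{cor:mirrors}
A mirror is either a straight segment or an analytic arc whose curvature vanishes nowhere. In the second case we call it {\rm curved}; it extends as a mirror beyond its endpoints. If two curved mirrors have a common tangent line, then they touch it at the same point, and their extensions coincide near that point.
\end{corollary}

\begin{proof}
The set of points near which a mirror is not straight is closed, and by Lemma \ref{lem:tangent} it is also open. For the last claim, orient both mirrors along the common tangent. By (\ref{eq:normal}), both are envelopes of the same level curve of $I$.
\end{proof}

\subsection{The Case When One Mirror Is a Conic}

In suitable Cartesian coordinates, the classical integral of the billiard in a conic is
\begin{equation}\label{eq:Lambda}
\Lambda=\begin{cases}
a\sin^2\varphi+b\cos^2\varphi-p^2 & \text{for } x^2/a+y^2/b=1,\ a\ne b,\\
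p & \text{for a circle centred at the origin},\\
p\sin\varphi & \text{for a parabola with focus $0$ and axis } y=0.
\end{cases}
\end{equation}
The curved envelopes of its level curves are the conics confocal with the given one. Here confocal circles are concentric, and confocal parabolas share the focus and the axis. Reflection in each of these conics preserves $\Lambda$; see \cite{KT,Bo2}.

\begin{lemma}\label{lem:conic}
If one curved mirror of $I$ lies on a conic, then every curved mirror of $I$ lies on a confocal conic.
\end{lemma}

\begin{proof}
Let $\lambda$ be the value of $\Lambda$ on the tangents of the given mirror. The function $\Lambda-\lambda$ has order one along these tangents. Apply (\ref{eq:hess}) to $I$ and to $\Lambda$. It follows that, for a suitable constant $c_k$, the function $I-c-c_k(\Lambda-\lambda)^k$ has order greater than $k$. This function is again invariant under the reflection, so the step can be repeated. Hence $dI\wedge d\Lambda$ vanishes to infinite order along the tangents, and therefore on all of $\mathcal L(U)$.

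For any other curved mirror, substitute (\ref{eq:normal}) into $dI\wedge d\Lambda=0$. The term of lowest order shows that $\Lambda$ is constant on its tangents.
\end{proof}

\section{Closed Polygons at a Corner}\label{sec:corner}

In this section and the next two, $\gamma_1$ and $\gamma_2$ are curved mirrors of $I$ which cross transversally at the origin $O$. Each is parametrized by arc length measured from $O$. Let $\alpha_1,\alpha_2$ be their tangent angles at $O$, and put $\theta=\alpha_2-\alpha_1$. Let $\sigma_i$ be the reflection in $\gamma_i$. It is analytic near every line through $O$ which is transversal to $\gamma_i$.

\subsection{A Closure Theorem}

\begin{proposition}\label{prop:closure}
The number $\theta/\pi$ is rational. If $n\ge2$ is its denominator, then $(\sigma_1\sigma_2)^n$ is the identity near the line $(\alpha_1+\delta,0)$, for each small $\delta\ne0$.
\end{proposition}

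\begin{proof}
By (\ref{eq:normal}), the function $I(\varphi,0)$ is not constant. It is invariant under both maps $\varphi\mapsto2\alpha_i-\varphi$, hence under the shift by $2\theta$. So $\theta/\pi$ is rational.

The map $(\sigma_1\sigma_2)^n$ preserves area and $I$, and it fixes the curve $p=0$ pointwise. For small $\delta\ne0$ we have $\partial_\varphi I(\alpha_1+\delta,0)\ne0$. Near such a point, choose coordinates $(I,t)$ in which the area form is $dI\wedge dt$ and the curve $p=0$ is given by $t=0$. The map has the form $(I,t)\mapsto(I,t+g(I))$, and $g=0$ because the curve $t=0$ is fixed.
\end{proof}

Let $\ell_0(s,\delta)$ be the line which leaves the point $V_0=\gamma_1(s)$ at the angle $\delta$ with the tangent. Reflect it in $\gamma_2,\gamma_1,\gamma_2,\dots$ in turn. For $|s|\ll|\delta|\ll1$ we obtain a closed polygon with vertices $V_j$ and sides on lines $\ell_j$, where $j$ is taken modulo $2n$. The line $\ell_{j-1}$ is reflected to $\ell_j$ at $V_j$. Denote by $s_j$ the arc length parameter of $V_j$, and by $\delta_j$ the angle from the tangent at $V_j$ to $\ell_{j-1}$. Thus $s_{2n}=s$ and $\delta_{2n}=-\delta$.

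\subsection{Polygons with a Tangent Side}

We now regard $s$ and $\delta$ as complex variables. Two holomorphic involutions act near $(0,0)$. The first is $\iota(s,\delta)=(s,-\delta)$. The second, $\tau$, keeps the line $\ell_0$ and replaces $V_0$ by the other nearby point of $\ell_0\cap\gamma_1$. If $\kappa(s)$ is the curvature of $\gamma_1$, then
\begin{equation}\label{eq:tau}
\tau(s,\delta)=\bigl(s+2\delta/\kappa(s),\ -\delta\bigr)+O(\delta^2).
\end{equation}
In particular, $s$ and $s\circ\tau$ are local coordinates.

\begin{lemma}\label{lem:extend}
The polygon depends holomorphically on $(s,\delta)$ in a connected $\tau$-invariant neighbourhood $S$ of $(0,0)$. For $1\le j<n$, the functions $s_j$ and $\delta_j$ depend only on the line $\ell_0$. For $0\le j\le n$,
\begin{equation}\label{eq:sym}
s_{2n-j}=s_j\circ\iota,\qquad \sin\delta_{2n-j}=-\sin\delta_j\circ\iota .
\end{equation}
None of the functions $s_j$ is constant on the curve $\delta=0$.
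\end{lemma}

\begin{proof}
At $s=0$ we have $\delta_j=(-1)^{j-1}(\delta-j\theta)$. So the first $n-1$ reflections remain transversal at $\delta=0$. Their composition $\Phi$ is biholomorphic near $\ell_0(0,0)$. Following the polygon from $V_0$ in both directions, we see that all vertices except $V_n$ extend holomorphically, and that
$$
\ell_{n-1}=\Phi\circ\ell_0,\qquad \ell_n=\Phi\circ\ell_0\circ\iota .
$$
The directions of these two lines differ by $\delta$ times a unit, and their coordinates $p$ differ by a multiple of $\delta$. Hence their intersection point $V_n$ is holomorphic and even in $\delta$. By analytic continuation, it stays on its mirror and the reflection law holds there. This also gives (\ref{eq:sym}).

For small $s\ne0$, the tangent $\ell_0(s,0)$ misses $O$. The transversal reflections are local bijections which preserve the pencil through $O$, so $\ell_1,\dots,\ell_{n-1}$ miss $O$ as well. Thus $s_j(s,0)\ne0=s_j(0,0)$.
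\end{proof}

\begin{lemma}\label{lem:web}
{\rm(a)} If $i\not\equiv j$ modulo $2n$, then $ds_i\wedge ds_j\not\equiv0$.

{\rm(b)} Let $n\ge3$. On no open subset of $S$ is $\sin\delta_n/\sin\delta$ the product of a function of $s$ and a function of $s_n$.
\end{lemma}

\begin{proof}
Expand in powers of $s$, with $\delta\notin\theta\mathbb Z+\pi\mathbb Z$ fixed. To first order, the line $\ell_{j-1}$ has $p=s_j\sin\delta_j$, and each reflection changes the sign of $p$. Therefore
$$
s_j=s\,\frac{\sin\delta}{\sin(\delta-j\theta)}+O(s^2).
$$
This proves (a) when $i\not\equiv j$ modulo $n$.

Let $\psi_j$ be the tangent angle at $V_j$, and let $\kappa_j\ne0$ be the curvature at $O$ of the mirror containing $V_j$. The reflection law reads $\delta_{j+1}=\psi_j-\delta_j-\psi_{j+1}$. Hence
$$
(-1)^{n-1}\delta_n=\delta+\psi_0+2\sum_{j=1}^{n-1}(-1)^j\psi_j+(-1)^n\psi_n .
$$
Put $\delta_*=(-1)^{n-1}\delta_n+n\theta$ and $s_*=s_n\cos n\theta=\pm s_n$. Then $\sin\delta_*=\pm\sin\delta_n$, and
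$$
\delta_*=\delta+s\,\vartheta(\delta)+O(s^2),\qquad s_*=s+s^2\eta(\delta)+O(s^3),
$$
where
$$
\vartheta(\delta)=\const+2\sum_{j=1}^{n-1}(-1)^j\kappa_j\frac{\sin\delta}{\sin(\delta-j\theta)} .
$$
By (\ref{eq:area}), $\sin\delta_*\,ds_*\wedge d\delta_*=\sin\delta\,ds\wedge d\delta$. The terms of first order in $s$ give
$$
2\eta\sin\delta=-(\vartheta\sin\delta)' .
$$
The points $\theta,\dots,(n-1)\theta$ are distinct and non-zero modulo $\pi$. At each of them $\vartheta$ has a simple pole, so $\eta'$ has a triple pole. In particular $\eta'\not\equiv0$, and $ds\wedge ds_n\not\equiv0$. The same computation, started at $V_j$, gives $ds_j\wedge ds_{j+n}\not\equiv0$. This completes the proof of (a).

Suppose that (b) fails, and put
$$
\xi=\log\frac{\sin\delta_*}{\sin\delta}=s\,\vartheta\cot\delta+O(s^2).
$$
The meromorphic function $B=\partial_\delta\xi/\partial_\delta s_*$ is locally a function of $s_*$, so $dB\wedge ds_*=0$ on all of $S$. We have
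$$
B=s^{-1}\beta(\delta)+O(1),\qquad \beta=(\vartheta\cot\delta)'/\eta',
$$
and the leading term of $dB\wedge ds_*$ is $s^{-1}\beta'\,d\delta\wedge ds$. So $\beta$ is constant. Since $n\ge3$, one of the poles of $\vartheta$ differs from $\pi/2$ modulo $\pi$. There $(\vartheta\cot\delta)'$ has a pole of order exactly two, so $\beta$ has a simple zero. This is a contradiction.
\end{proof}

\section{Algebraicity of the Mirrors}\label{sec:algebraic}

\begin{proposition}\label{prop:algebraic}
If $n\ge3$, then $\gamma_1$ and $\gamma_2$ lie on algebraic curves.
\end{proposition}

The idea is as follows. The polygons with parameters $(s,\delta)$ and $\tau(s,\delta)$ share the vertices $V_1,\dots,V_{n-1}$, but start at two different points of $\gamma_1$. If $\gamma_1$ is transcendental, we can deform the mirrors infinitesimally so that both polygons stay closed, while $\gamma_1$ moves near only one of these two points. This turns out to be impossible where the two points merge.

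\medskip

\begin{proof}
By symmetry, it is enough to treat $\gamma_1$. Suppose that its coordinates $x(s)$, $y(s)$ are algebraically independent over $\mathbb C$.

\smallskip

\noindent{\bf A Linear Relation.}
Let $K$ be the field of meromorphic functions on $S$. Let $K_j\subset K$ consist of the functions $g(s_j)$, with $g$ meromorphic on a fixed small disc containing $s_j(S)$. Denote by $\Omega_K$ the $K$-space of K\"ahler differentials of the abstract field $K$ over $\mathbb C$, and by $D:K\to\Omega_K$ the universal derivation. We use two standard facts about an intermediate field $\mathbb C\subset K'\subset K$. The map $K\otimes_{K'}\Omega_{K'}\to\Omega_K$ is injective. Elements which are algebraically independent over $K'$ have differentials which are linearly independent modulo its image.

Let $e_j$ be the unit direction of $\ell_j$, and $\nu_j=e(\psi_j+\pi/2)$ the normal at $V_j$. Write $V_{j+1}-V_j=t_je_j$. Since $e_j\cdot De_j=0$ and $e_{j-1}-e_j=2\sin\delta_j\,\nu_j$, we have
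$$
D\sum_jt_j=\sum_je_j\cdot(DV_{j+1}-DV_j)=2\sum_j\sin\delta_j\,\omega_j,
\qquad \omega_j:=\nu_j\cdot DV_j\in\Omega_{K_j}.
$$
The same formula holds for ordinary differentials, and then its right side is zero. So $\sum t_j$ is a constant, and
\begin{equation}\label{eq:rel}
\sum_{j=1}^{2n}\sin\delta_j\,\omega_j=0,
\qquad
\sum_{j=1}^{2n}(\sin\delta_j\circ\tau)\,\tau^*\omega_j=0 .
\end{equation}
The second relation is the image of the first under the automorphism $\tau^*$ of $K$. By Lemma \ref{lem:extend}, $\tau^*\omega_j=\omega_j$ for $1\le j<n$.

\smallskip

\noindent{\bf Abel's Elimination.}
A meromorphic vector field $\partial$ acts on $\Omega_K$ by the Lie derivative
$$
\partial(a\,Db)=(\partial a)\,Db+a\,D(\partial b).
$$
Let $\omega_j^{(k)}\in\Omega_{K_j}$ be the $k$-th derivative of $\omega_j$ along $d/ds_j$. All these differentials vanish on the derivation $d/ds_j$, and therefore
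\begin{equation}\label{eq:lie}
\partial\omega_j^{(k)}=(\partial s_j)\,\omega_j^{(k+1)} .
\end{equation}

Fix $j$. Consider a linear relation among the $\omega_i^{(k)}$ which involves the index $j$ and some index $i\ne j$. Divide it by the coefficient of the highest derivative of $\omega_i$, and apply a non-zero vector field with $\partial s_i=0$. The order in $\omega_i$ drops. The index $j$ survives, because $\partial s_j\ne0$ by Lemma \ref{lem:web}(a). No new index appears. Starting with the first relation (\ref{eq:rel}), we can thus eliminate all indices other than $j$, one after another.

It follows that $\omega_j,\omega_j',\omega_j'',\dots$ are linearly dependent over $K$, and hence over $K_j$. In other words, $\omega_j$ satisfies a linear ordinary differential equation $(E_j)$, whose coefficients are meromorphic functions of $s_j$.

Let $N$ be the span of all $\omega_j^{(k)}$ and $\tau^*\omega_j^{(k)}$, and let $N_0$ be the span of the $\tau^*\omega_{2n}^{(k)}$. Both spaces have finite dimension over $K$ and are stable under vector fields. Since $s$ and $s\circ\tau$ are independent variables, $x(s)$ and $y(s)$ remain algebraically independent over $\tau^*K_{2n}$. Consequently,
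\begin{equation}\label{eq:notin}
\omega_{2n}\notin N_0 .
\end{equation}

\smallskip

\noindent{\bf Passage to Functions.}
By the last claim of Lemma \ref{lem:extend}, there is a point $m_0\in S$ on the curve $\delta=0$ such that each $s_j(m_0)$ is a non-singular point of $(E_j)$. Take small discs about the points $s_j(m_0)$ which are free of singular points. Take a ball about $m_0$ which is mapped into these discs by all $s_j$ and $s_j\circ\tau$.

By (\ref{eq:notin}), $N/N_0$ has a basis whose first element is the class of $\omega_{2n}$. In this basis, the commuting operators $\partial_s$ and $\partial_\delta$ define a completely integrable linear system with meromorphic coefficients. At a generic point $m$ of the ball, choose a solution whose first component is non-zero. It defines a $K$-linear map $\mathcal F$ from $N$ to the meromorphic germs at $m$. This map commutes with $\partial_s$ and $\partial_\delta$, vanishes on $N_0$, and does not vanish on $\omega_{2n}$.

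By (\ref{eq:lie}),
$$
\mathcal F\omega_j=f_j(s_j),\qquad \mathcal F\tau^*\omega_j=g_j(s_j\circ\tau),
$$
where $f_j$ and $g_j$ are solutions of $(E_j)$. They extend holomorphically to the chosen discs, and
$$
f_j=g_j\quad(1\le j<n),\qquad f_{2n}\not\equiv0,\qquad g_{2n}=0 .
$$
Apply $\mathcal F$ to the two relations (\ref{eq:rel}). The resulting identities hold on the whole ball. Compose the second one with $\tau$ and subtract it from the first. Near $m_0$ we obtain
\begin{equation}\label{eq:half}
\sum_{j=n}^{2n}(f_j-g_j)(s_j)\,\sin\delta_j=0 .
\end{equation}

\smallskip

\noindent{\bf Parity.}
Let $A$ be the sum of the first and the last term of (\ref{eq:half}):
$$
A=(f_n-g_n)(s_n)\sin\delta_n-f_{2n}(s)\sin\delta .
$$
By (\ref{eq:sym}), $A\circ\iota=-A$. The other terms of (\ref{eq:half}) depend only on the line $\ell_0\circ\iota$. Hence $A\circ\iota$ depends only on $\ell_0$, and $A\circ\tau=A$.

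If $A\not\equiv0$, its order along $\delta=0$ is odd by the first symmetry, and even by the second one and (\ref{eq:tau}). So $A\equiv0$. As $f_{2n}\not\equiv0$, this contradicts Lemma \ref{lem:web}(b).
\end{proof}

\section{Algebraic Mirrors and Their Caustics}\label{sec:caustic}

Let $P$ be the complex projective plane of lines $vx-uy=w$. The {\it isotropic} lines, $u^2+v^2=0$, form two pencils. We call an irreducible curve in $P$ {\it non-isotropic} if it is neither of these pencils. The following result of Glutsyuk is stated here in the dual form.

\begin{theorem}{\rm\cite[Theorem 1.25]{Gl2}}\label{th:poly}
Let $\Gamma$ be an irreducible plane algebraic curve which is not a line. Suppose that reflection at generic points of $\Gamma$ preserves a non-constant function $G(u,v,w)/(u^2+v^2)^k$, where $G$ is a homogeneous polynomial of degree $2k$. Then $\Gamma$ is a conic.
\end{theorem}

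\begin{proposition}\label{prop:conic}
If $\gamma_1$ and $\gamma_2$ lie on irreducible algebraic curves $\Gamma_1$ and $\Gamma_2$, then one of these curves is a conic.
\end{proposition}

\begin{proof}
Suppose that both degrees $d_1,d_2$ are at least $3$. The curves $\Gamma_1$ and $\Gamma_2$ may coincide.

\smallskip

\noindent{\bf Chains of Reflections.}
A {\it chain} of length $m$ is a sequence $\ell_0,X_1,\ell_1,\dots,X_m,\ell_m$ in which $\ell_{j-1}$ is reflected to $\ell_j$ at $X_j$. The points $X_j$ are taken alternately on the two curves, and consecutive points are distinct. For each choice of the first curve, the chains with generic $\ell_0$ form a variety $Y_m$. It is a finite covering of a Zariski open subset of $P$.

Forgetting the last reflection gives a covering $Y_{m+1}\to Y_m$. Its degree is $d_1$ or $d_2$, except that it is $d_1-1$ when $\Gamma_1=\Gamma_2$ and $m\ge1$. Call $m$ {\it free} if, for both choices of the first curve, $Y_m$ is irreducible and the monodromy of this covering is the full symmetric group. Chains can be reversed, so the same then holds for forgetting the first reflection.

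The monodromy of the intersection of an irreducible plane curve with a generic line is the full symmetric group \cite[Chapter III, \S1]{ACGH}. Hence $0$ is free, and when $\Gamma_1=\Gamma_2$, so is $1$. On the other hand, $2n$ is not free. Otherwise Proposition \ref{prop:closure} would give $\ell_{2n}=\ell_0$ on all of $Y_{2n}$, whereas different choices of $X_{2n}$ give different lines $\ell_{2n}$. Choose a free $m$ such that $m+1$ is not free, with $m\ge1$ if $\Gamma_1=\Gamma_2$.

A chain of length $m$ can be extended at either end, and $Y_{m+2}$ is the fibre product of these two coverings of $Y_m$. If their splitting fields were linearly disjoint over $\mathbb C(Y_m)$ for both choices of the first curve, then $m+1$ would be free. So, for one choice, they have a non-trivial common Galois subextension. Every non-trivial quotient of a symmetric group maps onto $\mathbb Z/2$, and a symmetric group has only one subgroup of index two. Therefore the two coverings have the same discriminant, modulo squares.

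Let $\Delta_i\in\mathbb C(P)$ be the discriminant of the monic polynomial whose roots are the abscissae of the points of $\ell\cap\Gamma_i$. Removing a root which belongs to the ground field changes a discriminant by a square. We have thus shown that
\begin{equation}\label{eq:square}
\Delta(\ell_0)/\Delta'(\ell_m)\quad\text{is a square in }\mathbb C(Y_m),
\end{equation}
where $\Delta,\Delta'\in\{\Delta_1,\Delta_2\}$ correspond to the reflections added at the two ends.

Let $\mathcal D$ and $\mathcal D'$ be the finite sets of non-isotropic curves along which $\Delta$ and $\Delta'$, respectively, have odd order. They are not empty, because $\Delta_i$ has odd order along the dual curve $\Gamma_i^*$. If $\Gamma_1\ne\Gamma_2$, then $\Delta_2$ has order zero along $\Gamma_1^*$, so (\ref{eq:square}) excludes $m=0$. Thus $m\ge1$ in all cases.

\smallskip

\noindent{\bf An Invariant Family of Lines.}
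Let $\ell$ be a generic line of a non-isotropic curve $C\subset P$. A {\it good step} is the reflection of $\ell$ at a point $X\in\ell\cap\Gamma_i$, where the intersection is transversal and $X$ is not common to all lines of $C$. Then $X$ moves with $\ell$, so it is a generic point of $\Gamma_i$. A good step is locally biholomorphic on $P$ and takes $C$ to a non-isotropic curve. Its inverse is a good step. Only finitely many curves are obtained from $C$ in this way.

A good step in $\Gamma_i$ always exists. If $C=\Gamma_i^*$, then $\ell$ has $d_i-2>0$ transversal intersections with $\Gamma_i$. If $C$ is a pencil, then $\ell$ meets $\Gamma_i$ transversally away from the centre. For any other $C$, all intersections are transversal.

Suppose that a chain of the type $Y_m$ consists of good steps and passes through curves $C_0,\dots,C_m$. Comparing orders in (\ref{eq:square}), we get
\begin{equation}\label{eq:parity}
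C_0\in\mathcal D\iff C_m\in\mathcal D' .
\end{equation}
We claim that some finite set of curves $\mathcal C\supset\mathcal D$ is closed under all good steps in one of $\Gamma_1$, $\Gamma_2$. That curve will be denoted by $\Gamma$.

If $\Gamma_1\ne\Gamma_2$, let $\Gamma$ be the curve containing $X_1$. Let $\mathcal C$ consist of $\mathcal D$ and its images under good steps in $\Gamma$. Take such an image $C_1$, and continue by good steps to some $C_m$. By (\ref{eq:parity}), $C_m\in\mathcal D'$. Applying (\ref{eq:parity}) once more, we see that every good step in $\Gamma$ takes $C_1$ into $\mathcal D$.

If $\Gamma_1=\Gamma_2$, then $\mathcal D=\mathcal D'$. Let $\mathcal C$ consist of the curves reached from $\mathcal D$ by chains of at most $m-1$ good steps. One more good step either undoes the last one or gives a longer chain. A chain of length $m$ ends in $\mathcal D$, by (\ref{eq:parity}). This proves the claim.

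\smallskip

\noindent{\bf A Rational Integral.}
Let $H(u,v,w)=0$ be the reduced equation of the union of the curves in $\mathcal C$. Restrict $H$ to the lines through a generic point $X\in\Gamma$. We obtain a binary form in $(u,v)$. By biduality, its roots are simple, except possibly the tangent direction of $\Gamma$. Reflection at $X$ fixes the tangent direction. It permutes the other roots, since it acts on them by good steps.

Thus reflection multiplies the binary form by a constant, which is $\pm1$ because reflection is an involution. The non-constant function $H^2/(u^2+v^2)^{\deg H}$ is therefore invariant. By Theorem \ref{th:poly}, $\Gamma$ is a conic, contrary to our assumption.
\end{proof}

For right angles, we use the following part of Glutsyuk's classification of $4$-reflective billiards. It is a converse to the planar case of the theorem on virtual reflection configurations in \cite{DR1}.

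\begin{theorem}{\rm\cite{Gl1}}\label{th:four}
Suppose that four analytic arcs, none of them straight, carry a two-parameter family of closed quadrilaterals which obey the reflection law for lines, with transversal reflections and distinct consecutive vertices. Then opposite arcs lie on the same conic, and the two conics are confocal.
\end{theorem}

We can now prove the local theorem.

\begin{theorem}\label{th:corner}
Let two regular $C^2$ arcs, neither of them straight, have a common point $O$ and different tangent lines at $O$. The point $O$ may be their endpoint. Suppose that reflections in both arcs preserve a non-constant analytic function on the lines meeting a convex neighbourhood of the arcs. Then the arcs lie on confocal conics. In particular, they are orthogonal.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:mirrors}, the arcs extend to curved mirrors which cross at $O$. Let $n$ be as in Proposition \ref{prop:closure}. If $n=2$, the mirrors lie on conics by Theorem \ref{th:four}. If $n\ge3$, one of them lies on a conic by Propositions \ref{prop:algebraic} and \ref{prop:conic}. In both cases, Lemma \ref{lem:conic} shows that they lie on confocal conics.
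\end{proof}

The arcs in this theorem may be arbitrarily short. Since confocal conics are orthogonal, the case $n\ge3$ does not in fact occur.

\section{Classification of Integrable Tables}\label{sec:tables}

The last ingredient is the near-boundary Birkhoff conjecture for smooth ovals.

\begin{theorem}{\rm\cite[Theorem 1.1]{OA1}, \cite{OA2}}\label{th:oval}
Consider the billiard inside a simple closed $C^\infty$ curve of positive curvature. Suppose that an invariant open annulus in the phase cylinder contains all states with a sufficiently small positive angle of reflection. If this annulus is continuously foliated by non-contractible closed curves, each of them invariant, then the curve is an ellipse or a circle.
\end{theorem}

\begin{theorem}\label{th:main}
The billiard in a table $\Omega$ has a non-constant analytic first integral if and only if one of the following holds:

\smallskip

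\noindent$1)$ all sides are straight, and the angle between any two of them is a rational multiple of $\pi$;

\noindent$2)$ the sides lie on concentric circles and on lines through their centre;

\noindent$3)$ the sides lie on confocal ellipses and hyperbolas, and on their two axes;

\noindent$4)$ the sides lie on parabolas with a common focus and axis, on this axis, and on the perpendicular to it through the focus.

\smallskip

\noindent In each of these cases, there is a non-constant integral which is polynomial in the velocity.
\end{theorem}

\begin{proof}
Sufficiency is classical \cite{Bo1,Bo2}. In case $1)$, if the sides have directions in $\alpha+\frac\pi q\mathbb Z$, then $\cos q(\varphi-\alpha)$ is an integral. In the other cases, the listed lines change the function $\Lambda$ of (\ref{eq:Lambda}) at most by a sign, so $\Lambda^2$ is an integral.

For necessity, take $U$ and $I$ as in Section \ref{sec:mirrors}. Each side is a mirror of $I$, so it is either straight or curved.

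\smallskip

\noindent{\bf Straight Sides Give Symmetries.}
Let $\rho$ be the symmetry of the plane in the line of a straight side. The functions $I$ and $I\circ\rho$ agree on the lines crossing that side. The set $\mathcal L(U)\cap\mathcal L(\rho U)$ is connected: its lines of a given direction form an interval, which contains the line through a fixed point of the side. So the two functions agree on this set, and $I$ extends to the lines meeting the convex hull of $U\cup\rho U$.

Repeat this with all straight sides in turn, infinitely many times. We may then assume that $U$ and $I$ are invariant under the group $G$ generated by these symmetries. In particular, $G$ maps mirrors to mirrors.

\smallskip

\noindent{\bf Polygons.}
Let all sides be straight, and suppose that the lines of two of them meet at a point $Q$ at an angle incommensurable with $\pi$. Then $G$ contains a dense group of rotations about $Q$, so the infinitesimal rotation about $Q$ annihilates $I$. Since $\Omega$ is bounded, the line of some side misses $Q$. Reflecting in that line, we find that the infinitesimal rotation about a second point also annihilates $I$. The two vector fields are independent on a dense set of lines, so $I$ is constant. This contradiction gives case $1)$.

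\smallskip

\noindent{\bf Continuation of a Curved Side.}
Now let $\Omega$ have a curved side. We show that some curved mirror lies on a conic. If two curved mirrors meet transversally, this follows from Theorem \ref{th:corner}. Assume that no two do.

Let $O$ be an endpoint of a curved side $\gamma$. If the next side is curved, it is tangent to $\gamma$ at $O$. By Corollary \ref{cor:mirrors}, it is then the analytic continuation of $\gamma$. If the next side is straight, with symmetry $\rho$, the same corollary shows that $\gamma$ and $\rho\gamma$ lie on one analytic arc near $O$. This arc is curved and symmetric, so the straight side is normal to it, and $\rho\gamma$ continues $\gamma$.

The same holds for the images of the curved sides under $G$. Hence $\gamma$ continues indefinitely in both directions, as an analytic mirror made of congruent copies of finitely many sides. Its curvature has constant sign, and we orient it so that this sign is positive. Its tangents are then $p=h(\varphi)$, with $h$ analytic on all of $\mathbb R$ and $h+h''>0$. By Corollary \ref{cor:mirrors}, for each integer $j$,
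\begin{equation}\label{eq:unique}
h(\varphi+2\pi j)-h(\varphi)\quad\text{either has no zeros or vanishes identically.}
\end{equation}

Two of the pieces are copies of the same side with the same orientation. The isometry taking one to the other preserves the sign of the curvature, so it is a rotation or a translation. By analyticity, it maps the whole curve to itself, shifting $\varphi$ by some $\Theta\ne0$. If it is a non-trivial rotation, put the origin at its centre; then $h$ has period $\Theta$. If it is the translation by a vector $a$, then $\Theta\in2\pi\mathbb Z$ and $h(\varphi+\Theta)-h(\varphi)=a\wedge e(\varphi)$. This function has a zero, so by (\ref{eq:unique}) $h$ again has period $\Theta$.

In both cases $h(\varphi+2\pi)-h(\varphi)$ is periodic with mean value zero. By (\ref{eq:unique}), it vanishes identically. Thus $h$ is the support function of a simple closed analytic curve of positive curvature, and this curve is a mirror.

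By (\ref{eq:normal}), on the lines with $0<h(\varphi)-p\ll1$ we have
$$
|I-c|^{1/k}=|E|^{1/k}\,(h(\varphi)-p),
$$
with $E$ analytic and non-zero. The small positive level sets of this function are closed graphs over $\varphi$. Each of them is invariant under the billiard inside our closed curve, and together they foliate an annulus as in Theorem \ref{th:oval}. So the curve is an ellipse or a circle.

\smallskip

\noindent{\bf The Remaining Sides.}
We now know that some curved mirror lies on a conic. By Lemma \ref{lem:conic}, all curved mirrors lie on confocal conics, and in particular all curved sides do. If $\rho$ is the symmetry in a straight side, it maps a curved mirror to a curved mirror. Hence $\rho$ preserves the confocal family. For circles, this means that it fixes the centre. For ellipses and hyperbolas, it preserves the pair of foci. For parabolas, it fixes the focus and preserves the axis. These are the cases $2)$, $3)$ and $4)$.
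\end{proof}

\begin{example}{\rm
A table has no non-constant analytic first integral if one of its sides is not straight but has a point of zero curvature, or if a straight side is tangent to an adjacent curved one. The same is true if two curved sides meet transversally at an angle other than $\pi/2$ or $3\pi/2$, or if they meet at a right angle without being confocal conics. None of these conclusions depends on the rest of the boundary, or on Theorem \ref{th:oval}.}
\end{example}

\end{document}
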